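\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Area}{Area}

\title[Heat trace and first eigenvalue for large genera]{Heat trace and first eigenvalue of the Laplacian on compact surfaces for large genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ros proved that the supremum $\Lambda_1(g)$ of the normalized first eigenvalue in genus $g$ grows at most like $3.056\pi g$. We strengthen this to a sharp inequality for the whole spectrum. There is a universal $t_0$ such that every metric of area $4\pi(g-1)$ on a closed surface of genus $g\geq2$ satisfies
\[
\sum_{j\geq0}e^{-t\lambda_j}\geq(g-1)\int_{1/4}^\infty e^{-t\lambda}\tanh\big(\pi\sqrt{\lambda-1/4}\,\big)\,d\lambda,\qquad t\geq t_0 .
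\]
This gives $\Lambda_1(g)/g\to\pi$ and determines the least mixing time in genus $g$ up to a bounded error. We also find the optimal large genus constant for every sum $\sum\lambda_j^{-s}$, $s>1$, and an explicit bound for $\Lambda_1(g)$ that is new even for hyperbolic metrics.
\end{abstract}

\maketitle

\section{Introduction}

Consider a closed orientable surface $\Sigma$ of genus $g$ with a Riemannian metric $ds^2$. Write $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$ for the spectrum of its Laplacian and put
\[
\Lambda_1(g)=\sup_{ds^2}\ \lambda_1(ds^2)\Area(ds^2).
\]
Hersch \cite{hersch} found $\Lambda_1(0)=8\pi$, and Yang and Yau \cite{yy} extended his method to get $\Lambda_1(g)\leq8\pi\left[\frac{g+3}{2}\right]$. Karpukhin and Vinokurov \cite{kv} lowered the asymptotic slope from $4\pi$ to $3.416\pi$, and Ros \cite{ros} obtained
\begin{equation}\label{ros}
\limsup_{g\to\infty}\frac1g\Lambda_1(g)\leq4(3-\sqrt5)\pi\approx3.056\pi .
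\end{equation}

From now on $g\geq2$, and we call a metric \emph{normalized} if its area is $V=4\pi(g-1)$. Much more is known for hyperbolic metrics. Hide and Magee \cite{hm} constructed a sequence of them with $g\to\infty$ and $\lambda_1\to1/4$, so the constant in \eqref{ros} cannot be less than $\pi$. Random surfaces provide such examples in every large genus, see Anantharaman and Monk \cite{am}, Hide, Macera and Thomas \cite{hmt}, and He, Sun and Wu \cite{hsw}. In the other direction, Fortier Bourque and Petri \cite{fbp} deduced from the Selberg trace formula that hyperbolic metrics of large genus satisfy
\begin{equation}\label{fbp}
\lambda_1<\frac14+\frac{\pi^2}{(\log g+0.7436)^2}.
\end{equation}

We show that the hyperbolic plane is extremal among all metrics, for the first eigenvalue and also for sums over the whole spectrum. Let $\Theta(t)=\sum_{j\geq0}e^{-t\lambda_j}$ be the heat trace, and let $p(t)$ be the value on the diagonal of the heat kernel of $\mathbb H^2$. Our main result is Theorem \ref{heat}:

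\begin{quote}
\emph{There is a universal constant $t_0$ such that every normalized metric, in every genus $g\geq2$, satisfies
\begin{equation}\label{main}
\Theta(t)\geq V\,p(t)\qquad\text{for all } t\geq t_0 .
\end{equation}
For each $t$, the constant $p(t)$ is the best possible.}
\end{quote}

For hyperbolic metrics, \eqref{main} just compares the trace formula with its identity term. Here nothing is assumed about the curvature. The inequality is related to \eqref{ros} as Luttinger's heat trace inequality \cite{lutt} is related to the Faber--Krahn theorem. It implies that $\Lambda_1(g)/g\to\pi$. It also shows that the time at which $\sum_{j\geq1}e^{-t\lambda_j}$ falls to $1$ has infimum
\[
4\log g-6\log\log g+O(1)
\]
over normalized metrics (Corollary \ref{mix}). Compare the results of Lubetzky and Peres \cite{lp} on regular graphs.

The functional $\lambda_1\Area$ is the endpoint $s=\infty$ of a scale of power means. For $1<s<\infty$ put
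\[
\Lambda^{(s)}(g)=\sup_{ds^2}\ \Area(ds^2)\Big(\frac1{g-1}\sum_{j\geq1}\lambda_j^{-s}\Big)^{-1/s},
\]
\[
c_s=4\pi\Big(\int_{1/4}^\infty\lambda^{-s}\tanh\big(\pi\sqrt{\lambda-1/4}\,\big)d\lambda\Big)^{-1/s},
\]
and set $\Lambda^{(\infty)}=\Lambda_1$ and $c_\infty=\lim_{s\to\infty}c_s=\pi$. Theorems \ref{weights} and \ref{disc} give the optimal form of \eqref{ros} along the whole scale:

\begin{quote}
\emph{For $1<s\leq\infty$ we have $\Lambda^{(s)}(g)/g\to c_s$. Moreover
\begin{align}
\Lambda^{(s)}(g)&\leq c_s\,g+O\big((\log g)^s\big)\qquad\text{if } s<\infty,\label{means}\\
\Lambda_1(g)&\leq4\pi(g-1)\Big(\frac14+\frac{\pi^2}{(\log(g-1)+0.772)^2}\Big).\label{explicit}
\end{align}}
\end{quote}

The bound \eqref{explicit} holds for every $g\geq2$. For large $g$ it improves \eqref{fbp}, and it applies to all metrics.

The proof of \eqref{main} starts with conformal transplantation and Jensen's inequality for reciprocal eigenvalues, an idea of Laugesen and Morpurgo \cite{lm} for planar domains. This is not enough, because $e^{-t\lambda}$ is not a convex function of $1/\lambda$ when $\lambda$ is small. We use the decomposition of Korevaar \cite{kor} and Grigor'yan, Netrusov and Yau \cite{gny} to show that the small eigenvalues contribute more than their failure of convexity costs. For the analogous heat trace problem on the sphere see Morpurgo \cite{mor}. To prove \eqref{explicit} we extend the test maps of \cite{bly,kv,ros} from the tangent line of a projective curve to its full osculating flag. Maps into Grassmannians were used for eigenvalue bounds in \cite{agl}.

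We do not prove \eqref{main} for $t<t_0$, where we obtain only an integrated version. Nor do we determine the order of $\Lambda_1(g)-\pi g$.

\section{Preliminaries}

The letters $c,C$ denote positive constants, universal unless we indicate otherwise.

\subsection{The hyperbolic plane and finite coverings.}

The Plancherel measure of $\mathbb H^2$ defines the functional
\[
P(f)=\frac1{4\pi}\int_{1/4}^\infty f(\lambda)\tanh\big(\pi\sqrt{\lambda-1/4}\,\big)\,d\lambda,
\]
and
\begin{equation}\label{pt}
p(t)=P(e^{-t\lambda})\sim\frac{\sqrt\pi}{8}\,t^{-3/2}e^{-t/4}\qquad(t\to\infty).
\end{equation}
The heat kernel of $\mathbb H^2$ at distance $r$ satisfies $p_t(r)\leq Ct^{-1}e^{-r^2/8t}$. For these facts see \cite[Chapters 7 and 9]{buser}.

\begin{lemma}\label{kernel}
Let $X$ be a closed hyperbolic surface with systole at least $\varepsilon$ and heat kernel $p^X_t$. Then $0\leq p_t^X(x,x)-p(t)\leq C_\varepsilon$. If every noncontractible loop at $x$ has length at least $R\geq\max(1,32t)$, this difference is at most $C_\varepsilon e^{-R}$.
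\end{lemma}

\begin{proof}
The difference is $\sum_{\gamma\neq1}p_t(r_\gamma)$, where $r_\gamma\geq\varepsilon$ is the distance by which the deck transformation $\gamma$ moves a lift of $x$. At most $C_\varepsilon e^r$ terms have $r_\gamma\leq r$. For $t\leq1$ each term is at most $C_\varepsilon e^{-r_\gamma^2/16}$, and for $t\geq1$ we have $p^X_t(x,x)\leq p_1^X(x,x)$. This gives the first bound. Under the second hypothesis each term is at most $Ct^{-1}e^{-1/16t}e^{-2r_\gamma}\leq Ce^{-2r_\gamma}$, which gives the second.
\end{proof}

Let $ds^2$ be a normalized metric on $\Sigma$. Since $\pi_1(\Sigma)$ is residually finite, we can fix finite coverings $X_i\to\Sigma$ on which the systole of the conformal hyperbolic metric tends to infinity. On $X_i$ we write $d\mu$, $\lambda_j(X_i)$ and $\Theta_i$ for the area element, the eigenvalues and the heat trace of the lift of $ds^2$. We write $dA$ for the hyperbolic area element, and $\nu_j$, $e_j$ for the hyperbolic eigenvalues and $L^2(dA)$-orthonormal real eigenfunctions. The measures $d\mu$ and $dA$ have the same total mass $V_i$, and $V_i\to\infty$.

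\begin{lemma}\label{cover}
$(i)$ $\Theta(t)/V\geq\Theta_i(t)/V_i$ for all $t>0$.

$(ii)$ If $f$ is continuous with compact support, then $\sum_jf(\nu_j)e_j(x)^2\to P(f)$ as $i\to\infty$, uniformly in $x\in X_i$.
\end{lemma}

\begin{proof}
The heat kernel of $ds^2$ on $\Sigma$ is the sum over a fiber of the positive heat kernel of its lift. Keeping only the diagonal term gives $(i)$. For any points $x_i\in X_i$, Lemma \ref{kernel} shows that the Laplace transforms of the measures $\sum_je_j(x_i)^2\delta_{\nu_j}$ converge to $p(t)$. The continuity theorem for Laplace transforms gives $(ii)$.
\end{proof}

The following examples will show that our bounds are sharp.

\begin{lemma}\label{random}
There are $c>0$ and, for every large $g$, a hyperbolic surface $S_g$ of genus $g$ with $\lambda_1\geq\frac14-g^{-c}$ such that, putting $t_1=\frac c{16}\log g$,
\begin{align*}
\Theta(t)&\leq Vp(t)+Cg^{1-c}&&\text{for } 0<t\leq t_1,\\
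\Theta(t)-1&\leq Cg(\log g)^{-3/2}e^{-t(1/4-g^{-c})}&&\text{for } t\geq t_1 .
\end{align*}
\end{lemma}

\begin{proof}
For small enough $c>0$, a Weil--Petersson random surface has the following two properties with probability tending to $1$: its first eigenvalue is at least $\frac14-g^{-c}$ \cite{hmt}, and the points of injectivity radius less than $c\log g$ form a set of area at most $g^{1-c}$ \cite{monk}. For fixed small $\varepsilon$ and large $g$, its systole is at least $\varepsilon$ with probability at least $1-C\varepsilon^2$ \cite{mirza}. Let $S_g$ have all three properties.

Integrating Lemma \ref{kernel} with $R=2c\log g$ gives the first inequality. In particular $\Theta(t_1)\leq2Vp(t_1)$ for large $g$. The second follows from \eqref{pt} and $\Theta(t)-1\leq\Theta(t_1)e^{-\lambda_1(t-t_1)}$.
\end{proof}

\subsection{Osculating flags of a complex curve.}

Let $F:\Sigma\to\mathbb{C}\mathrm P^{N-1}$ be a holomorphic curve of degree $d$ which is \emph{full}, that is, lies in no hyperplane. A local lift of $F$ and its first $j$ derivatives span a subspace $E_j\subset\mathbb C^N$ of dimension $j+1$, except at finitely many points. The map $E_j$ extends holomorphically across those points. Its degree $d_j$ in the Pl\"ucker embedding satisfies $d_{j-1}-2d_j+d_{j+1}\leq2g-2$, with $d_{-1}=0$ and $d_0=d$, by the Pl\"ucker formulas \cite[Chapter 2, \S4]{gh}. Hence
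\begin{equation}\label{plucker}
d_j\leq(j+1)\big(d+j(g-1)\big).
\end{equation}
Let $\Pi_j$ be the orthogonal projection onto $E_j$, and use the norm $|Y|^2=\tr Y^2$ on Hermitian matrices. As for any holomorphic curve in a Grassmannian, the energy is $\int_\Sigma|\nabla\Pi_j|^2=4\pi d_j$. The test maps of \cite{ros} are $(1-2a)\Pi_0+a\Pi_1$.

\begin{lemma}\label{energy}
For real numbers $a_0,\dots,a_{N-2}$, the map $\sum a_j\Pi_j$ has energy $4\pi\sum a_j^2d_j$.
\end{lemma}

\begin{proof}
A derivative $d\Pi_j$ is Hermitian and interchanges $E_j$ and $E_j^\perp$. For a section $\sigma$ of $E_j$ we have $(d\Pi_j)\sigma=(I-\Pi_j)d\sigma$. This vector lies in $E_{j+1}$, and it vanishes if $\sigma$ is a section of $E_{j-1}$. So, in a unitary basis adapted to the flag, $d\Pi_j$ has entries only in the positions $(j,j+1)$ and $(j+1,j)$. The $d\Pi_j$ are therefore pointwise orthogonal.
\end{proof}

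\section{Concentration and center of mass}

We first control the concentration of an area measure by its small eigenvalues. Let $X$ be one of the coverings $X_i$, with hyperbolic systole greater than $6$. Consider the Hilbert space
\[
\mathcal H=\Big\{u\in W^{1,2}(X):\int u\,dA=0\Big\},\qquad\langle u,u\rangle=\int|\nabla u|^2 ,
\]
whose inner product is the same for both metrics. The formula $\langle Bu,u\rangle=\int u^2d\mu$ defines a compact positive operator $B$ on $\mathcal H$, with eigenvalues $b_0\geq b_1\geq\cdots$. By the min-max principle,
\begin{equation}\label{minmax}
\lambda_j(X)\leq1/b_j\qquad(j\geq0).
\end{equation}
Let $n(a)$ be the number of $b_j$ greater than $a$. The next lemma bounds the low frequency part of the large $b_j$ in terms of their number, however large they are.

\begin{lemma}\label{loss}
There is a universal constant $C_0$ with the following property. If $0<a\leq b$, $L\geq1/5$ and $Q$ is the spectral projection of $B$ for $(b,\infty)$, then
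\[
\sum_{0<\nu_j\leq L}\langle BQe_j,e_j\rangle\leq C_0\,L\,a\,\big(n(a)+1\big).
\]
\end{lemma}

\begin{proof}
Distances are hyperbolic. Choose a maximal $1$-separated set $\{x_l\}$ and partition $X$ into measurable cells $D_l\subset B(x_l,1)$. Each ball $B(x_l,2)$ meets at most $C$ others, so these balls split into at most $C$ families of disjoint balls.

\emph{Step 1: the mass of the heavy cells.} We use \cite[Theorem 1.1]{gny}: given a nonzero finite nonatomic measure on $\mathbb R^2$ and $k\geq1$, there are $k$ annuli $\{r\leq|z-z_0|<R\}$, each carrying at least a fraction $c/k$ of the mass, whose doubles $\{r/2\leq|z-z_0|<2R\}$ are disjoint.

Identify $B(x_l,3)$ conformally with a Euclidean disc and apply this to $\mu|_{D_l}$. For each annulus take a function with values in $[0,1]$ and energy at most $C$, equal to $1$ on the annulus and to $0$ outside its double. Multiply it by a fixed cutoff, equal to $1$ on $B(x_l,1)$ and supported in $B(x_l,2)$. The energy is still at most $C$. If $\mu(D_l)>0$, the products span a $k$-dimensional space of functions supported in $B(x_l,2)$ whose nonzero elements satisfy
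\[
\int u^2d\mu>\frac{\mu(D_l)}{C_1k}\int|\nabla u|^2 ,
\]
with $C_1$ universal.

Call $D_l$ \emph{heavy} if $\mu(D_l)\geq C_1a$, and let $Y$ be the union of the heavy cells. For each of them take $k=[\mu(D_l)/C_1a]\geq\mu(D_l)/2C_1a$. One of the disjoint families then provides a space of dimension at least $c\mu(Y)/a$ on which $\int u^2d\mu>a\int|\nabla u|^2$. Intersecting it with $\mathcal H$ lowers the dimension by at most one, so
\begin{equation}\label{heavy}
\mu(Y)\leq Ca\big(n(a)+1\big).
\end{equation}

\emph{Step 2: functions of low frequency.} Let $W$ be the span of the $e_j$ with $0<\nu_j\leq L$. For $0<r\leq1$ the interior elliptic estimate reads
\[
u(x)^2\leq C\int_{B(x,r)}\big(r^{-2}u^2+r^2(\Delta u)^2\big)\,dA .
\]
Taking $r=(5L)^{-1/2}$ and summing over the cells, we get
\begin{equation}\label{sup}
\sum_l\sup_{D_l}u^2\leq CL\int u^2dA\qquad(u\in W).
\end{equation}
The choice $u=\sum e_j(x)e_j$ shows that $\sum_{0<\nu_j\leq L}e_j(x)^2\leq CL$ at every point.

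Split the Gram matrix $G=\big(\int e_je_k\,d\mu\big)$ of this basis of $W$ as $G'+G''$, integrating over $X\setminus Y$ and over $Y$ respectively. Both matrices are positive semidefinite. By \eqref{sup} and \eqref{heavy},
\[
\|G'\|\leq CLa,\qquad\tr G''\leq CLa\big(n(a)+1\big).
\]
Hence the sum of the $n(a)$ largest eigenvalues of $G$ is at most $CLa(n(a)+1)$.

\emph{Step 3.} Define $J:\mathbb R^{\dim W}\to\mathcal H$ by $J\xi=\sum\xi_je_j$. The sum in the statement is $\tr(Q\,B^{1/2}JJ^*B^{1/2})$. The projection $Q$ has rank $n(b)\leq n(a)$, and $B^{1/2}JJ^*B^{1/2}$ has the same nonzero eigenvalues as $J^*BJ=G$. So this trace is at most the sum of the $n(a)$ largest eigenvalues of $G$.
\end{proof}

Now let $f$ be a smooth decreasing function on $[0,\infty)$ that tends to $0$ at infinity. Put $\varphi(x)=f(1/x)$, $\varphi(0)=0$, and
\[
\psi(\lambda)=-\lambda f'(\lambda)=\frac1\lambda\,\varphi'\Big(\frac1\lambda\Big),\qquad\|f\|=\frac15\,\psi\Big(\frac15\Big)+\int_{1/5}^\infty\psi(\lambda)\,d\lambda .
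\]

\begin{proposition}\label{jensen}
Suppose that, for some $b>5$, the function $\varphi$ is convex on $[0,b]$ and
\begin{equation}\label{cond}
\int_5^b\big(\varphi'(a)-\varphi'(5)\big)\frac{da}{a}\geq C_0\|f\| .
\end{equation}
Then
\[
\liminf_{i\to\infty}\frac1{V_i}\sum_{j\geq0}f\big(\lambda_j(X_i)\big)\geq P(f).
\]
\end{proposition}

\begin{proof}
Fix a continuous function $0\leq\chi\leq1$ with compact support in $[1/5,\infty)$. On $X=X_i$, with $Q$ as in Lemma \ref{loss}, put
\[
D=\sum_{j\geq1}\chi(\nu_j)\psi(\nu_j)\langle BQe_j,e_j\rangle .
\]
On $[1/5,\infty)$ the function $\psi$ is nonincreasing, by convexity, and integrable, by \eqref{cond}. Integrate Lemma \ref{loss} against the measure $-d\psi(L)$. Since $-\int_{1/5}^\infty L\,d\psi(L)=\|f\|$, we get
\begin{equation}\label{D}
D\leq C_0\|f\|\,a\big(n(a)+1\big)\qquad(5\leq a\leq b).
\end{equation}

Let $\varphi_0$ be the convex function that equals $\varphi$ on $[0,5]$ and continues along the tangent line at $5$. On $[0,b]$ write $\varphi=\varphi_0+\varphi_1$. Both terms are nonnegative. By \eqref{minmax} and the monotonicity of $\varphi$,
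\[
\sum_jf\big(\lambda_j(X)\big)\geq\sum_j\varphi(b_j)\geq\tr\varphi_0(B-BQ)+\sum_j\varphi_1\big(\min(b_j,b)\big).
\]
We estimate the two terms separately. By \eqref{D} and \eqref{cond}, the last sum is
\begin{equation}\label{gain}
\int_5^b\big(\varphi'(a)-\varphi'(5)\big)\,n(a)\,da\geq D-\varphi(b).
\end{equation}

Compute the trace in the orthonormal basis $e_j/\sqrt{\nu_j}$, $j\geq1$, of $\mathcal H$. The diagonal entries are nonnegative, so we may multiply the $j$-th one by $\chi(\nu_j)$. In that entry we bound $\varphi_0$ from below by its tangent line at $1/\nu_j\leq5$. This gives
\begin{equation}\label{tangent}
\tr\varphi_0(B-BQ)\geq\sum_{j\geq1}\chi(\nu_j)\Big(f(\nu_j)+\psi(\nu_j)\Big(\int e_j^2\,d\mu-1\Big)\Big)-D .
\end{equation}
The term $D$ cancels when we add \eqref{gain} and \eqref{tangent}. Writing $k(x)=\sum_j\chi(\nu_j)\psi(\nu_j)e_j(x)^2$, we are left with
\[
\sum_jf\big(\lambda_j(X)\big)\geq\sum_j\chi(\nu_j)f(\nu_j)+\int k\,(d\mu-dA)-\varphi(b).
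\]
By Lemma \ref{cover}$(ii)$, the sum on the right is $V_i(P(\chi f)+o(1))$, and $k$ converges uniformly to a constant. The two measures have the same mass, so the integral is $o(V_i)$. Finally let $\chi$ increase to $1$ on $[1/4,\infty)$.
\end{proof}

For the explicit bound \eqref{explicit} we need to control the center of mass of the maps in Lemma \ref{energy}. We use the convexity argument of Kempf and Ness \cite{kn}.

\begin{proposition}\label{center}
Let $F:\Sigma\to\mathbb C\mathrm P^{N-1}$ be a full curve, $d\mu$ the area element of a conformal metric, and $a_0,\dots,a_{N-2}>0$. Then $F$ has a projective image for which $\int_\Sigma\sum a_j\Pi_j\,d\mu$ is a multiple of the identity.
\end{proposition}

\begin{proof}
Let $Z_j(x)$ be a matrix whose columns are an orthonormal basis of $E_j(x)$. For a traceless Hermitian matrix $Y$ put
\[
\Phi(Y)=\sum_ja_j\int_\Sigma\log\det\big(Z_j^*e^YZ_j\big)\,d\mu .
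\]
This function is continuous and $\Phi(0)=0$. Let $Y\neq0$, and choose unitary coordinates in which $Y$ is diagonal with entries $y_1\geq\dots\geq y_N$. The Cauchy--Binet formula gives
\[
\det\big(Z_j^*e^{tY}Z_j\big)=\sum_{|S|=j+1}|m_S|^2\exp\Big(t\sum_{l\in S}y_l\Big),
\]
where the $m_S$ are the maximal minors of $Z_j$. So $\Phi(tY)$ is convex in $t$.

Away from finitely many points, the minor for $S=\{1,\dots,j+1\}$ is a nonzero multiple of the Wronskian of the first $j+1$ coordinates of $F$. This Wronskian is not identically zero, because $F$ is full. By dominated convergence,
\[
\lim_{t\to\infty}\frac1t\Phi(tY)=\mu(\Sigma)\sum_ja_j(y_1+\dots+y_{j+1})>0 .
\]
Thus the closed set $\{\Phi\leq0\}$ is star-shaped about $0$ and contains no ray from $0$. It is therefore compact, and $\Phi$ attains its minimum at some $Y$.

Vary $e^Y$ along $e^{Y/2}e^{\epsilon Y'}e^{Y/2}$, with $Y'$ traceless and Hermitian. We find $\int\sum a_j\tr(\Pi_j'Y')\,d\mu=0$, where $\Pi'_j$ is the projection onto $e^{Y/2}E_j$. Hence $e^{Y/2}F$ is the required curve.
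\end{proof}

\section{Sharp bounds for the spectrum of the Laplacian}

We begin with the main result.

\begin{theorem}\label{heat}
There is a universal $t_0$ such that $\Theta(t)\geq4\pi(g-1)\,p(t)$ for every $g\geq2$, every normalized metric and every $t\geq t_0$. For no $t$ can $p(t)$ be replaced by a larger constant independent of $g$.
\end{theorem}

\begin{proof}
Take $f(\lambda)=e^{-t\lambda}$, $t\geq20$ and $b=10$. Then $\varphi(x)=e^{-t/x}$ is convex on $[0,10]$, and
\[
\|f\|=\Big(\frac t{25}+\frac15+\frac1t\Big)e^{-t/5}\leq te^{-t/5}.
\]
The left side of \eqref{cond} is at least
\[
\frac1{10}\big(\varphi(10)-\varphi(5)-5\varphi'(5)\big)=\frac1{10}\Big(e^{-t/10}-\Big(1+\frac t5\Big)e^{-t/5}\Big).
\]
So \eqref{cond} holds for all $t\geq t_0$, where $t_0$ depends only on $C_0$. Lemma \ref{cover}$(i)$ and Proposition \ref{jensen} now give
\[
\frac{\Theta(t)}V\geq\liminf_{i\to\infty}\frac{\Theta_i(t)}{V_i}\geq p(t).
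\]
For fixed $t$, the surfaces $S_g$ of Lemma \ref{random} have $\Theta(t)/V\to p(t)$, which proves the last assertion.
\end{proof}

Define the \emph{mixing time} $\tau(ds^2)$ by $\sum_{j\geq1}e^{-\tau\lambda_j}=1$. At time $\tau/2$ the heat operator on functions of mean zero has Hilbert--Schmidt norm $1$.

\begin{corollary}\label{mix}
The infimum of $\tau$ over normalized metrics of genus $g$ is $4\log g-6\log\log g+O(1)$.
\end{corollary}

\begin{proof}
Let $t=4\log g-6\log\log g+x$, with $x$ fixed and $g$ large. By Theorem \ref{heat} and \eqref{pt}, every normalized metric has $\Theta(t)\geq ce^{-x/4}$, which exceeds $2$ if $x$ is negative enough. By Lemma \ref{random}, the surface $S_g$ has $\Theta(t)-1\leq Ce^{-x/4}$, which is less than $1$ if $x$ is large enough.
\end{proof}

Theorem \ref{heat} also contains the optimal constant in \eqref{ros}. It is enough to consider the genera with $\Lambda_1(g)>\Lambda_1(g-1)$. For these, Petrides \cite{petrides} proved that $\Lambda_1(g)$ is attained by the metric of a branched minimal immersion into a sphere by first eigenfunctions. Theorem \ref{heat} passes to this metric by uniform approximation of its conformal factor. After normalization the sphere has radius $\sqrt{2/\lambda_1}$, which is bounded below by the Yang--Yau inequality. The Michael--Simon inequality \cite{ms} and Nash's heat kernel bound then give $\Theta(1)\leq Cg$. Thus
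\[
Vp(t)-1\leq Cg\,e^{-(t-1)\lambda_1},
\]
and $t=3\log g$ yields $\lambda_1\leq\frac14+O(\log\log g/\log g)$. Theorem \ref{disc} below gives a better remainder by an independent argument.

We next include the small times, by integrating against a weight.

\begin{theorem}\label{weights}
Let $w\geq0$ be a nonzero nondecreasing function on $(0,\infty)$, of polynomial growth, with $\int_0^1w(t)\,dt/t<\infty$. Put $f(\lambda)=\int_0^\infty w(t)e^{-t\lambda}dt$. For $g\geq g_0(w)$, every normalized metric satisfies
\[
\sum_{j\geq1}f(\lambda_j)\geq V\,P(f)-\int_0^{5\log g}w(t)\,dt-1 .
\]
On the surfaces $S_g$ the same sum is at most $V\,P(f)+O_w(g^{1-c'})$, with $c'>0$ universal.
\end{theorem}

\begin{proof}
We check that $f_T(\lambda)=\int_0^Tw(t)e^{-t\lambda}dt$ satisfies the hypotheses of Proposition \ref{jensen} for all large $T$. Let $\varphi_T(x)=f_T(1/x)$ and $\varphi(x)=f(1/x)$. First,
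\[
\|f_T\|\leq M:=\int_0^\infty w(t)\Big(\frac t{25}+\frac15+\frac1t\Big)e^{-t/5}dt<\infty .
\]
We may take $w$ right continuous, and $w(0+)=0$. Integration by parts gives
\begin{equation}\label{second}
\lambda^{-3}\varphi_T''(1/\lambda)=(\lambda f_T)''=\int_{(0,T]}t^2e^{-t\lambda}dw(t)-T^2w(T)e^{-T\lambda}.
\end{equation}
Letting $T\to\infty$ shows that $\varphi$ is strictly convex. Hence we can fix $b$ with
\[
\int_5^b\big(\varphi'(a)-\varphi'(5)\big)\frac{da}a>C_0M .
\]
Since $\varphi_T'\to\varphi'$ uniformly on $[5,b]$, condition \eqref{cond} holds for $f_T$ when $T$ is large.

Choose $t_*$ with $w(t_*)>0$. For $T\geq t_*$, the right side of \eqref{second} is at least $c_we^{-t_*\lambda}-T^2w(T)e^{-T\lambda}$. When $T$ is large this is positive for all $\lambda\geq1/b$, so $\varphi_T$ is convex on $[0,b]$.

Lemma \ref{cover}$(i)$ and Proposition \ref{jensen} now give $\int_0^Tw\Theta\geq V\int_0^Twp$ for $T\geq T_0(w)$. Therefore
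\[
\sum_{j\geq1}f(\lambda_j)\geq\int_0^Tw\,(\Theta-1)\geq V\,P(f)-\int_0^Tw-V\int_T^\infty wp .
\]
For $T=5\log g$ the last term tends to $0$, by \eqref{pt}. The statement about $S_g$ follows by integrating the two bounds of Lemma \ref{random} against $w$.
\end{proof}

The weight $w(t)=t^{s-1}/\Gamma(s)$ gives $f(\lambda)=\lambda^{-s}$. This proves \eqref{means} and $\Lambda^{(s)}(g)/g\to c_s$ for $1<s<\infty$. The indicator function of $[t,\infty)$ gives, for every fixed $t>0$ and all large $g$,
\begin{equation}\label{integrated}
\sum_{j\geq1}\frac{e^{-t\lambda_j}}{\lambda_j}\geq V\int_t^\infty p(u)\,du-5\log g-1 .
\end{equation}

It remains to treat the endpoint $s=\infty$.

\begin{theorem}\label{disc}
Let $g\geq2$, and let $\nu$ be the least positive Neumann eigenvalue on radial functions of the hyperbolic disc of area $4\pi(g-1)$. Every normalized metric satisfies
\[
\lambda_1\leq\nu\leq\frac14+\frac{\pi^2}{\big(\log(g-1)+\log16-2\big)^2}.
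\]
In particular \eqref{explicit} holds and $\Lambda_1(g)/g\to\pi$.
\end{theorem}

\begin{proof}
The disc has radius $R$ with $\cosh R=2g-1$. Let $\rho$ be the distance to its center and put $y=\sinh^2(\rho/2)\in[0,g-1]$. The area element for radial functions is $4\pi\,dy$, and $|\nabla y|^2=y(1+y)$. The eigenfunction $h(y)$ for $\nu$, with $h(0)=1$, has mean zero and changes sign once. So $y(1+y)h'(y)=-\nu\int_0^yh$ is negative for $0<y<g-1$.

For $d>2g$, a complete linear system of degree $d$ embeds $\Sigma$ as a full curve in $\mathbb C\mathrm P^{N-1}$, where $N=d-g+1$. Put $h_j=h((g-1)j/N)$ for $0\leq j<N$, let $\bar h$ be the average of these numbers, and take $a_j=h_j-h_{j+1}>0$. At every point the map
\[
u=\sum_ja_j\Pi_j+(h_{N-1}-\bar h)I
\]
has the eigenvalues $h_j-\bar h$, so it is traceless. By Proposition \ref{center} we may assume that it has mean zero. Using its components as test functions, we get from Lemma \ref{energy} and \eqref{plucker}
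\[
\lambda_1(g-1)\sum_{j=0}^{N-1}(h_j-\bar h)^2\leq\sum_{j=0}^{N-2}(j+1)\big(d+j(g-1)\big)(h_j-h_{j+1})^2 .
\]
Divide by $N$ and let $d\to\infty$. The Riemann sums converge and give
\[
\lambda_1\int_0^{g-1}h^2dy\leq\int_0^{g-1}y(1+y)h'^2\,dy=\nu\int_0^{g-1}h^2dy .
\]
This is the first inequality.

We now estimate $\nu$, with primes denoting derivatives in $\rho$. The function $v=-\sqrt{\sinh\rho}\;h'$ is positive on $(0,R)$, vanishes at $R$, is of order $\rho^{3/2}$ at $0$, and solves
\[
-v''+qv=\Big(\nu-\frac14\Big)v,\qquad q=\frac3{4\sinh^2\rho}.
\]
Hence $\nu=\frac14+r^2$ with $r>0$. Define the continuous angle $\theta$ by $\tan\theta=rv/v'$ and $\theta(0)=0$. Then $\theta(R)=\pi$ and $\theta'=r-(q/r)\sin^2\theta$. So $z=\theta/r$ satisfies $z'\geq1-qz^2$.

Let $v_0$ be obtained in the same way as $v$, but from the radial eigenfunction of $\mathbb H^2$ with eigenvalue $1/4$. This eigenfunction is
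\[
\frac2\pi e^{-\rho/2}K\big(\sqrt{1-e^{-2\rho}}\,\big)=\frac2\pi e^{-\rho/2}\big(\rho+\log4+O(\rho e^{-2\rho})\big),
\]
where $K$ is the complete elliptic integral, whose classical expansion may be differentiated term by term. As $v_0''=qv_0$, the function $v_0$ is positive and increasing, and $z_0=v_0/v_0'$ satisfies $z_0'=1-qz_0^2$. Thus $z_0-\rho$ decreases, and by the expansion its limit is $\log4-2$.

Both $z$ and $z_0$ tend to $0$ at $\rho=0$, and $(z-z_0)'\geq-q(z+z_0)(z-z_0)$. So $z-z_0$ is nondecreasing wherever it is negative, which forces $z\geq z_0$. At $\rho=R$ we obtain
\[
\frac\pi r\geq R+\log4-2\geq\log\big(4(g-1)\big)+\log4-2 .
\]
This is the second inequality, and \eqref{explicit} follows because $\log16-2>0.772$. The surfaces $S_g$ give $\liminf\Lambda_1(g)/g\geq\pi$.
\end{proof}

It is natural to ask whether Theorem \ref{heat} holds for all $t>0$. We expect that it does, and \eqref{integrated} is the integrated form of this statement up to a logarithmic error. A proof would need a further idea, since for $t<8$ the function $e^{-t\lambda}$ fails to be convex in $1/\lambda$ even on the spectrum of the hyperbolic plane.

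\end{document}
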